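\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
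\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\title{Instantons of small charge on Riemannian four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study anti-self-dual connections with compact, simple and simply connected structure group $G$ on a closed oriented four-manifold $X$, endowed with an arbitrary Riemannian metric. We prove that $X$ carries unobstructed instantons with holonomy $G$ in every charge $k\ge t(G)(\lfloor b^+/2\rfloor+1)$, where $t(G)$ is the least number of long root vectors generating the complexified Lie algebra of $G$. For $G=\SU(2)$, this lowers the coefficient $4/3$ in Taubes' existence theorem to $1$ and removes the genericity assumption on the metric.

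We then show that the bound is optimal for every $G$ when $b^+=1$, and for $\SU(2)$ and $\Sp(n)$ when $b^+\equiv 3 \pmod 4$. For $\SU(n)$, $\Sp(n)$ and $\Spin(2n)$ it is optimal up to the additive constant $t(G)$, for all odd values of $b^+$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The first non-trivial solution of the anti-self-duality equation was written down in \cite{BPST}, for the group $\SU(2)$ on the round sphere $S^4$. Soon afterwards Atiyah, Hitchin and Singer determined, for each simple group, the charges in which $S^4$ carries instantons that do not reduce to a smaller group, see \cite[\S 8]{AHS}. Taubes \cite{T1} grafted such solutions onto any closed oriented Riemannian four-manifold with $b^+=0$, where $b^+$ is the dimension of the space of self-dual harmonic $2$-forms.

When $b^+>0$, these forms obstruct the grafting, and several instantons must be arranged so that their obstructions cancel. This was understood by Taubes \cite{T2}, see also \cite{Do}. For $\SU(2)$ he proved that irreducible instantons exist for any metric once the charge $k$ is large, and that for a generic metric it suffices to take $k\ge \frac43 b^+$, with a correction for small values of $b^+$. On projective surfaces, where $b^+=2p_g+1$ and instantons correspond to stable bundles, algebraic methods give better estimates. Gieseker \cite{Gi} constructed stable bundles of rank $2$ with $c_1=0$ and $c_2\ge 4(\lfloor p_g/2\rfloor+1)$, and Artamkin \cite{Ar} did so in rank $n$ for $c_2>(n+1)\max(1,p_g)$.

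This leaves a basic question: starting from which charge does \emph{every} Riemannian four-manifold with given $b^+$ carry instantons near which the moduli space is cut out transversally? To our knowledge the answer was not known even to leading order in $b^+$, and even for $\SU(2)$. The difficulty is that, for an arbitrary smooth metric, the harmonic forms may be in very special position, and there is no complex structure to help one exploit this.

\medskip

Here we give a bound which holds for all metrics and all simple, simply connected groups, and we prove that it is optimal in infinitely many cases. We first fix the terminology.

\begin{definition}
Let $X$ be a closed, connected, oriented Riemannian four-manifold and let $G$ be a compact, simple, simply connected Lie group. A \textbf{$G$-instanton} is a connection $B$ on a principal $G$-bundle $P\to X$ such that $F_B^+=0$. Its \textbf{charge} is the integer $k$ which classifies $P$, normalised so that $k=c_2$ for $G=\SU(n)$. We say that $B$ is \textbf{unobstructed} if
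\[
d_B^+:\Omega^1(\ad P)\to\Omega^+(\ad P)
\]
is surjective.
\end{definition}

Our first result is the following.

\begin{mthm}\label{main:existence}
Let $t(G)$ be the integer given by:
\begin{itemize}
\item[$(\heartsuit)$] $t(G)=n$ for $G=\SU(n)$, $n\ge2$;
\item[$(\clubsuit)$] $t(G)=2n$ for $G=\Sp(n)$, $n\ge1$;
\item[$(\diamondsuit)$] $t(G)=\lceil n/2\rceil$ for $G=\Spin(n)$, $n\ge7$;
\item[$(\spadesuit)$] $t(G)=4$ for $G=G_2$, and $t(G)=5$ for $G=F_4,E_6,E_7,E_8$.
\end{itemize}
Then every closed, connected, oriented Riemannian four-manifold $X$ carries an unobstructed $G$-instanton of charge $k$ with holonomy group $G$, for all
\[
k\ge t(G)\left(\left\lfloor \frac{b^+(X)}{2}\right\rfloor+1\right).
\]
\end{mthm}

For $\SU(2)$ the condition reads $k\ge b^++1$ if $b^+$ is odd and $k\ge b^++2$ if $b^+$ is even. No assumption is made on the metric or on the fundamental group of $X$. On the other hand, one cannot drop the hypothesis that $G$ is simply connected: on ruled surfaces, the least $c_2$ of a stable bundle with suitable $c_1$ is unbounded as the polarisation varies, see \cite[Theorem 3.1]{LQ}.

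The proof rests on Taubes' obstructed gluing, which reduces the problem to finding a transverse zero of an explicit finite-dimensional map. The new point is the construction of this zero. We place a cluster of $t(G)$ small instantons at each of $\lfloor b^+/2\rfloor+1$ points. The clusters are designed so that each of them interacts with the harmonic forms through a single self-dual vector, its axis. This splits the problem in two. One half concerns only $G$, and is solved using a theorem of Cohen, Steinbach, Ushirobira and Wales \cite{CSUW}. The other half concerns only $X$ and consists in choosing the axes. For this we use nothing about the metric beyond unique continuation.

\medskip

We next ask how far the bound can be lowered. Let $k_0(G,b)$ be the least integer such that every $X$ with $b^+(X)=b$ carries an unobstructed instanton with holonomy $G$ in every charge $k\ge k_0(G,b)$.

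\begin{mthm}\label{main:sharp}
The following hold.
\begin{enumerate}[label=\roman*)]
\item \label{sharp-i} For every $G$ we have $k_0(G,1)=t(G)$.
\item \label{sharp-ii} If $b\equiv3\pmod 4$, then $k_0(\Sp(n),b)=n(b+1)$ for all $n\ge1$. In particular $k_0(\SU(2),b)=b+1$.
\item \label{sharp-iii} If $b$ is odd and $G$ is $\SU(n)$, $\Sp(n)$ or $\Spin(2n)$, then
\[
t(G)\,\frac{b-1}{2}\le k_0(G,b)\le t(G)\,\frac{b+1}{2}.
\]
\end{enumerate}
\end{mthm}

We do not claim optimality in the remaining cases. For instance, when $b^+=0$ the construction of \cite{T1} already works in smaller charge. Note also that Main Theorem \ref{main:sharp} is about unobstructed instantons and arbitrary metrics. It does not determine the least charge of obstructed instantons, nor the least charge for a generic metric.

\medskip

Here is the plan of the article. In \S\ref{sec:gen} we set up the finite-dimensional problem. We solve it in \S\ref{sec:conf}, treating first the axes and then the clusters. In \S\ref{sec:glue} we turn the solution into an instanton and prove Main Theorem \ref{main:existence}. Finally, in \S\ref{sec:sharp} we prove Main Theorem \ref{main:sharp} by looking at the projective plane and at elliptic surfaces.

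\section{Generalities}\label{sec:gen}

\subsection{Self-dual harmonic forms}

We write $H$ for the space of self-dual harmonic $2$-forms on $X$, and we put
\[
b=\dim H,\qquad h=\lfloor b/2\rfloor+1,\qquad\mbox{so that}\quad b\le 2h-1.
\]
An oriented orthonormal coframe $(dy^1,\ldots,dy^4)$ at a point $x$ determines a \textbf{standard basis} of $\Lambda^+_x$, namely
\[
e_1=dy^{12}+dy^{34},\qquad e_2=dy^{13}+dy^{42},\qquad e_3=dy^{14}+dy^{23}.
\]
We give $\Lambda_x^+$ the scalar product and the orientation for which the standard bases are exactly the oriented orthonormal bases. A non-zero vector $w\in\Lambda^+_x$ determines an isotropic line
\[
N(w)=\C(e_2+\ii e_3)\subset\Lambda^+_x\otimes\C,
\]
where $(e_1,e_2,e_3)$ is any standard basis with $w=|w|e_1$. Note that $N(w)\cap N(-w)=0$. All scalar products are extended to complexifications bilinearly.

\begin{lemma}\label{lem:rank}
Let $U\subset H$ be a subspace. The points $x$ at which the evaluation map $U\to\Lambda^+_x$ has rank at least $\min(2,\dim U)$ form a dense open subset of $X$.
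\end{lemma}

\begin{proof}
Openness is clear. By unique continuation \cite{Aro}, a non-zero element of $H$ does not vanish on any non-empty open set. This settles the case $\dim U\le1$. Suppose that $\omega,\omega'\in U$ are linearly independent, but pointwise dependent on a non-empty open set. On some ball we have $\omega\neq0$ and $\omega'=\varphi\omega$ for a smooth function $\varphi$. Both forms are closed, so $d\varphi\wedge\omega=0$. A non-zero self-dual form is non-degenerate, hence $\varphi$ is a constant. Then $\omega'-\varphi\omega$ vanishes on the ball, a contradiction.
\end{proof}

\subsection{Root triples}

Let $\g$ be the Lie algebra of $G$, with an invariant scalar product. The highest root $\theta$ determines a subalgebra $\su(2)\subset\g$. Choose a basis $(u_1,u_2,u_3)$ of it such that
\begin{equation}\label{eq:triple}
[u_1,u_2]=-2u_3,\qquad [u_2,u_3]=-2u_1,\qquad [u_3,u_1]=-2u_2.
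\end{equation}
We denote by $\cT\subset\g^3$ the $G$-orbit of this basis and call its elements \textbf{root triples}. The cone $\cC=\R_{>0}\cdot\cT$ is a smooth manifold, homogeneous under $\R_{>0}\times G$.

Given a root triple $u$, we set $z=u_2+\ii u_3$, and we let $\g_j\subset\g_\C$ be the eigenspace of $\ad u_1$ with eigenvalue $\ii j$. Since $\theta$ is a long root, we have
\begin{equation}\label{eq:grading}
\g_\C=\bigoplus_{j=-2}^2\g_j,\qquad \g_2=\C z,\qquad \overline{\g_j}=\g_{-j},\qquad [\bar z,z]=-4\ii u_1.
\end{equation}
The $G_\C$-conjugates of $z$ are the \textbf{long root vectors}. We need the following result, which is stated in \cite{CSUW} in terms of extremal elements. Over $\C$ these are exactly the long root vectors, as is also shown there.

\begin{theorem}[\cite{CSUW}]\label{thm:CSUW}
The least number of long root vectors which generate the Lie algebra $\g_\C$ is the integer $t(G)$ of Main Theorem \ref{main:existence}.
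\end{theorem}

\subsection{Configurations}

Consider points $x_1,\ldots,x_k$ of $X$, not necessarily distinct, and a standard basis $(e^j_a)$ at each $x_j$. These data define a map
\[
\mu:\cC^k\to\Hom(H,\g),\qquad \mu(M)(\omega)=\sum_{j=1}^k\sum_{a=1}^3\langle\omega(x_j),e^j_a\rangle M^j_a.
\]
This is the leading term of the gluing obstruction of \cite{T2,Do}.

\begin{definition}
A \textbf{configuration} of length $k$ consists of points and bases as above, together with an element $M\in\cC^k$. It is \textbf{good} if:
\begin{enumerate}[label=\roman*)]
\item $\mu(M)=0$;
\item the differential of $\mu$ at $M$ is surjective;
\item the elements $M^j_a$ generate the Lie algebra $\g$.
\end{enumerate}
\end{definition}

It is enough to find one good configuration of minimal length, because of the next lemma.

\begin{lemma}\label{lem:more}
If there is a good configuration of length $k$, then for every $k'\ge k$ there is a good configuration of length $k'$ whose points are distinct.
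\end{lemma}

\begin{proof}
Move the points and the bases slightly, so that the points become distinct. Add $k'-k$ further distinct points, with any standard bases, and attach to them the element $\varepsilon u\in\cC$, where $u\in\cT$ and $\varepsilon>0$ is small. As a function of its first $k$ arguments, the new map $\mu$ is $C^1$-close to the old one near $M$. By the implicit function theorem it has a zero close to $M$, at which it is a submersion. Generating $\g$ is an open condition.
\end{proof}

\section{Construction of good configurations}\label{sec:conf}

\subsection{The axes}

This subsection involves only the manifold. Its aim is the following result.

\begin{proposition}\label{prop:axes}
There are points $x_1,\ldots,x_h\in X$, not necessarily distinct, and non-zero vectors $w_i\in\Lambda^+_{x_i}$ such that:
\begin{enumerate}[label=\roman*)]
\item\label{axes-i} $\sum_{i}\langle\omega(x_i),w_i\rangle=0$ for all $\omega\in H$;
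\item\label{axes-ii} if $\kappa\in H\otimes\C$ satisfies $\kappa(x_i)\in N(w_i)$ for all $i$, then $\kappa=0$.
\end{enumerate}
\end{proposition}

Item \ref{axes-ii} imposes $2h$ linear conditions on $\kappa$, and item \ref{axes-i} is a relation among them. So there is no room to spare when $b$ is odd.

Let us outline the argument. Once the points are chosen, the solutions of \ref{axes-i} form a vector space $W$, and \ref{axes-ii} amounts to the independence of $h$ complex linear forms on $W$. We first solve the analogous problem for real linear forms. We then pass to complex ones, using the fact that the functions $|w_i|$ are independent square roots.

We use Rado's theorem \cite{Ra} in the following form. If $L_1,\ldots,L_m$ are subspaces of a vector space and $\dim\sum_{i\in I}L_i\ge|I|$ for all $I$, then there are linearly independent vectors $\ell_i\in L_i$. Step \ref{st:real} below is a case of the geometric Dilworth truncation of \cite{Lo}.

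\begin{proof}
Let $\varrho\le3$ be the maximal rank of the maps $H\to\Lambda_x^+$, and let $X^\circ$ be the open set where it is attained. If $b=\varrho=3$, then $h=2$ and we take $x_1=x_2\in X^\circ$ and $w_2=-w_1\neq0$. From now on we exclude this case.

\setcounter{step}{0}
\begin{step}[Choose the points]
For $J\subset\{1,\ldots,h\}$, let $U_J\subset H$ be the space of forms vanishing at $x_j$ for all $j\in J$. By Lemma \ref{lem:rank} we can choose $x_1,\ldots,x_h\in X^\circ$ one after the other, so that $U_J\to\Lambda^+_{x_i}$ has rank at least $\min(2,\dim U_J)$ for all $J\subset\{1,\ldots,i-1\}$. Imposing the points of $J$ in increasing order, we get
\begin{align}
\dim U_J&\le\max(0,\,b-2|J|)&&\mbox{for all $J$},\label{eq:UJ}\\
\dim U_J&\le\max(0,\,b-2|J|-1)&&\mbox{if $\varrho=3$ and $J\neq\emptyset$}.\label{eq:UJ3}
\end{align}
In particular the evaluation map $\ev:H\to E=\bigoplus_i\Lambda^+_{x_i}$ is injective. Let $W\subset E$ be the orthogonal complement of its image. Then \ref{axes-i} says that $w=(w_i)$ lies in $W$.
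\end{step}

\begin{step}[Estimate the projections of $W$]\label{st:proj}
For $I\neq\emptyset$, let $\pr_I$ be the projection of $W$ to $E_I=\bigoplus_{i\in I}\Lambda^+_{x_i}$. The orthogonal complement of $\pr_I(W)$ in $E_I$ is $\ev(U_{I^c})$. By \eqref{eq:UJ} and $b\le 2h-1$, it has dimension at most $2|I|-1$. Hence
\begin{equation}\label{eq:proj}
\dim\pr_I(W)\ge|I|+1.
\end{equation}
So the quadratic form $q_i(w)=|w_i|^2$ on $W$ is positive semidefinite of rank at least $2$, and therefore irreducible in the polynomial ring $\R[W]$.

We claim that the $q_i$ are pairwise non-proportional. Suppose that $q_i$ and $q_j$ are proportional, with $i\neq j$, and put $I=\{i,j\}$. Then $\pr_i$ and $\pr_j$ have the same kernel. By \eqref{eq:proj}, $\pr_I(W)$ is the graph of an isomorphism $\Lambda^+_{x_i}\to\Lambda^+_{x_j}$. Its orthogonal complement is also the graph of an isomorphism, so $\varrho=3$ and $\dim U_{I^c}=3$. If $h\ge3$, then \eqref{eq:UJ3} gives $\dim U_{I^c}\le2$, which is absurd. Thus $h=2$ and $b=\varrho=3$, and this case was excluded.
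\end{step}

\begin{step}[Find independent real forms]\label{st:real}
For $\ell\in\Lambda^+_{x_i}\otimes\C$, write $\pr_i^*\ell$ for the linear form $w\mapsto\langle\ell,w_i\rangle$ on $W$. We show that there are $w^\circ\in W$ and $\ell_i\in\Lambda^+_{x_i}$ such that $w_i^\circ\neq0$ and $\ell_i\perp w_i^\circ$ for all $i$, and the forms $\pr_i^*\ell_i$ are independent.

Put $L_i=\pr_i^*(\Lambda^+_{x_i})\subset W^*$. By \eqref{eq:proj}, for each $j$ the family $L_1,\ldots,L_h,L_j$ satisfies the hypothesis of Rado's theorem. So, for $(\ell_i)$ in a non-empty Zariski open subset of $E$, the forms $\pr_i^*\ell_i$ are independent and their span does not contain $L_j$. Take $(\ell_i)$ in the intersection of these $h$ open sets. No projection $\pr_j$ vanishes on the common kernel of the forms $\pr_i^*\ell_i$, and we let $w^\circ$ be a general element of this kernel.
\end{step}

\begin{step}[Pass to isotropic vectors]
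Choose $c_i\in\Lambda^+_{x_i}$ with $w_i^\circ\times c_i=\ell_i$. For $w\in W$, define
\[
n_i(w)=|w_i|\,(w_i\times c_i)+\ii\,w_i\times(w_i\times c_i),\qquad
\Omega(w)=\bigwedge_{i=1}^h\pr_i^*n_i(w).
\]
Whenever $n_i(w)\neq0$, we have $w_i\ne0$ and $n_i(w)$ spans $N(w_i)$. Expanding the product gives
\[
\Omega=\sum_{I\subset\{1,\ldots,h\}}\Omega_I\prod_{i\in I}\sqrt{q_i},
\]
where each $\Omega_I$ is a polynomial map $W\to\bigwedge^hW^*\otimes\C$. By Step \ref{st:proj}, the $q_i$ are multiplicatively independent modulo squares in the field $\R(W)$. Hence the $2^h$ functions $\prod_{i\in I}\sqrt{q_i}$ are linearly independent over $\R[W]$. Taking real and imaginary parts, they are independent over $\C[W]$ too. For $I=\{1,\ldots,h\}$ we have $\Omega_I(w^\circ)=\bigwedge_i\pr_i^*\ell_i\neq0$. So there is $w\in W$ with $\Omega(w)\neq0$.

This $w$ satisfies \ref{axes-i} and has no zero component. Suppose that $\kappa\in H\otimes\C$ satisfies $\kappa(x_i)=\gamma_in_i(w)$, with $\gamma_i\in\C$. Since $\ev(\kappa)$ is orthogonal to $W$, we get $\sum_i\gamma_i\pr_i^*n_i(w)=0$. Thus all $\gamma_i$ vanish, and $\kappa=0$ because $\ev$ is injective.\qedhere
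\end{step}
\end{proof}

\subsection{The clusters}

We now turn to the group.

\begin{definition}
A \textbf{cluster} of size $t$ is a family of root triples $u^1,\ldots,u^t$ whose entries generate $\g$, and such that the vectors $z^p=u^p_2+\ii u^p_3$ satisfy $\sum_pz^p=0$.
\end{definition}

\begin{lemma}\label{lem:cluster}
There is a cluster of size $t(G)$.
\end{lemma}

\begin{proof}
For $\su(2)$, take the two triples $(u_1,\pm u_2,\pm u_3)$, with equal signs. For $\su(3)$, start from a triple for which $z$ is a multiple of the elementary matrix $E_{12}$, and take its conjugates under the real rotation of order three in the last two coordinates. The three vectors $z^p$ have sum zero and span $\langle E_{12},E_{13}\rangle$. Together with the $\bar z^p$ they generate $\mathfrak{sl}_3$.

In general we use copies of these two clusters. Let $Z\subset\PP(\g_\C)$ be the homogeneous variety of lines spanned by long root vectors. The group $\exp(\g_{-1}\oplus\g_{-2})$ fixes $\bar z$, and its orbit through $[z]$ is the open cell of $Z$. So a general pair of points of $Z$ is $G_\C$-conjugate to $([\bar z],[z])$, and lies in a conjugate of $\su(2)_\C$.

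If $t(G)$ is odd, then $G$ is not $\Sp(n)$, and $\theta=\alpha+\beta$ for two long roots $\alpha,\beta$. These define a subalgebra $\su(3)\subset\g$ which contains our $\su(2)$. Let us check that a general triple of points of $Z$ lies in a conjugate of $\su(3)_\C$. Such a triple is conjugate to
\[
\big([\bar z],\ [z],\ [\exp(\ad(v+c\bar z))z]\big),\qquad\mbox{with $c\in\C$ and $v\in\g_{-1}$ general}.
\]
Let $v_0\in\su(3)_\C$ be the sum of the two root vectors which lie in $\g_{-1}$. This is a principal nilpotent element of $\su(3)_\C$. It belongs to an $\mathfrak{sl}_2$-triple whose neutral element acts on $\g_j$ as $2j$, hence $[\g_0,v_0]=\g_{-1}$. So the connected group with Lie algebra $\g_0$, which fixes $[z]$ and $[\bar z]$, has a dense orbit through $v_0$. We may therefore assume $v=v_0$, and the assertion follows.

Now write $t(G)$ as a sum of terms equal to $2$ and at most one term equal to $3$. By Theorem \ref{thm:CSUW}, a general point of $Z^{t(G)}$ generates $\g_\C$. Hence $\g_\C$ is generated by subalgebras $\Ad(g_j)\su(2)_\C$ or $\Ad(g_j)\su(3)_\C$, one for each term, with $g_j\in G_\C$. This condition on the $g_j$ is Zariski open and $G$ is Zariski dense in $G_\C$, so we can take $g_j\in G$. The union of the corresponding conjugates of the two basic clusters is a cluster of size $t(G)$.
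\end{proof}

The next lemma is what makes clusters useful. It reflects the hyperk\"ahler structure of the minimal nilpotent orbit \cite{Kr}, but we give a direct proof.

\begin{lemma}\label{lem:conormal}
Let $(u^p)$ be a cluster and let $(\xi_1,\xi_2,\xi_3)\in\g^3$ be orthogonal to the tangent space of $\cC$ at each $u^p$. Put $\eta=\xi_2-\ii\xi_3$. Then
\[
[\xi_1,z^p]=[\eta,z^p]=0\qquad\mbox{for all $p$}.
\]
\end{lemma}

\begin{proof}
Fix $p$ and drop it from the notation. The tangent space of $\cC$ at $u$ is spanned by $u$ and by the triples $([\zeta,u_a])_a$, for $\zeta\in\g$. So $\sum_a[\xi_a,u_a]=0$ and $\sum_a\langle\xi_a,u_a\rangle=0$, that is,
\begin{equation}\label{eq:conormal}
[\xi_1,u_1]+\re[\eta,z]=0,\qquad\langle\xi_1,u_1\rangle+\re\langle\eta,z\rangle=0.
\end{equation}
Write $\xi_1=\sum_jy_j$ according to \eqref{eq:grading}, so that $y_{-j}=\bar y_j$. Let $c\bar z$ be the component of $\eta$ in $\g_{-2}$. Then $[\eta,z]$ lies in $\g_0\oplus\g_1\oplus\g_2$, and its component in $\g_0$ is $-4\ii c\,u_1$. Comparing components in the first equation of \eqref{eq:conormal}, we find that $c$ is real and that
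\[
[\eta,z]=-4\ii c\,u_1+2\ii y_1+4\ii y_2.
\]
The second equation becomes $\langle\xi_1,u_1\rangle=-c|z|^2$, where $|\cdot|$ is the Hermitian norm. Therefore
\begin{equation}\label{eq:positive}
\im\langle\xi_1,[\eta,z]\rangle=4c^2|z|^2+2|y_1|^2+4|y_2|^2\ge0.
\end{equation}

The left side of \eqref{eq:positive} is linear in $z$, and $\sum_pz^p=0$. So it vanishes for every $p$, which gives $c=0$ and $y_1=y_2=0$. Hence $[\eta,z]=0$, while $\xi_1$ lies in $\g_0$ and is orthogonal to $u_1$. Finally, $[\xi_1,z]$ belongs to $\g_2=\C z$ and
$\langle[\xi_1,z],\bar z\rangle=4\ii\langle\xi_1,u_1\rangle=0$. Thus $[\xi_1,z]=0$.
\end{proof}

\subsection{Placing the clusters along the axes}

\begin{theorem}\label{thm:good}
For all $k\ge t(G)h$ there is a good configuration of length $k$ whose points are distinct.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:more}, it suffices to find a good configuration of length $t(G)h$. Take $(x_i,w_i)$ as in Proposition \ref{prop:axes} and a cluster $(u^p)$ as in Lemma \ref{lem:cluster}. At $x_i$, choose a standard basis $(e^i_a)$ with $w_i=|w_i|e^i_1$. Our configuration is indexed by the pairs $(i,p)$. To such a pair we attach the point $x_i$, the basis $(e_a^i)$ and the element $M^{i,p}=|w_i|u^p$.

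The entries of $M$ generate $\g$. Since $\sum_pu^p_2=\sum_pu_3^p=0$, we have
\[
\mu(M)(\omega)=\Big(\sum_i\langle\omega(x_i),w_i\rangle\Big)\sum_pu_1^p=0.
\]

The dual of $\Hom(H,\g)$ is $H\otimes\g$. Let $\xi\in H\otimes\g$ annihilate the image of the differential of $\mu$ at $M$. Fix $i$ and write
\[
\xi(x_i)=\sum_ae^i_a\otimes\xi_a
=e^i_1\otimes\xi_1+\tfrac12(e^i_2+\ii e^i_3)\otimes\eta+\tfrac12(e^i_2-\ii e^i_3)\otimes\bar\eta,
\]
with $\eta=\xi_2-\ii\xi_3$. The triple $(\xi_a)$ satisfies the hypothesis of Lemma \ref{lem:conormal}, so $\xi_1$ and $\bar\eta$ commute with $\bar z^p$. Hence the element $[\xi,\bar z^p]$ of $H\otimes\g_\C$ takes a value in $N(w_i)\otimes\g_\C$ at $x_i$. This holds for all $i$, so Proposition \ref{prop:axes} gives $[\xi,\bar z^p]=0$. As $\xi$ is real, also $[\xi,z^p]=0$. The vectors $z^p,\bar z^p$ generate $\g_\C$, whose centre is trivial. We conclude that $\xi=0$.
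\end{proof}

\section{From configurations to instantons}\label{sec:glue}

In view of Theorem \ref{thm:good}, Main Theorem \ref{main:existence} follows from the next result.

\begin{theorem}\label{thm:glue}
If there is a good configuration of length $k$ with distinct points, then $X$ carries an unobstructed $G$-instanton of charge $k$ with holonomy $G$.
\end{theorem}

The method is that of Taubes \cite{T1,T2}, see also \cite[Chapter 7]{DK}. We give the argument in full, since we need it for any $G$ and we also need unobstructedness and the holonomy. In Steps \ref{g1}--\ref{g4} we graft $k$ basic instantons of size comparable to $\lambda$, solve the equation modulo $H\otimes\g$, and kill the remaining error by a degree argument. In Steps \ref{g5} and \ref{g6} we check the two further properties by letting $\lambda$ tend to zero. We write $\|\cdot\|_p$ for the $L^p$ norm, and we refer to \cite[Appendix C]{FU} for the Weitzenb\"ock formulae.

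\begin{proof}
Choose a small closed ball $K$ embedded in $\cC^k$, of dimension $b\dim G$ and centred at the given configuration, which $\mu$ maps diffeomorphically onto a neighbourhood of $0$. We may assume that at each $M\in K$ the differential of $\mu$ is surjective and the entries of $M$ generate $\g$. Write $M^j=s_ju^j$, with $s_j>0$ and $u^j\in\cT$. Throughout, $\lambda>0$ is small and the constants $C$ depend neither on $\lambda$ nor on $M\in K$.

\setcounter{step}{0}
\begin{step}[Define an approximate solution]\label{g1}
Around $x_j$ take normal coordinates $y$ inducing the given standard basis, and put $r=|y|$. Fix $\delta>0$ such that the coordinate balls of radius $2\delta$ are disjoint. Regard the $e_a$ as forms with constant coefficients, and let $\sigma_a$ be the contraction of $r^{-1}e_a$ with $\partial_r$. The $\sigma_a$ are pulled back from an orthonormal coframe of the unit sphere. Up to cyclic permutations, they satisfy
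\[
e_1=r\,dr\wedge\sigma_1+r^2\sigma_2\wedge\sigma_3,\qquad d\sigma_1=2\sigma_2\wedge\sigma_3.
\]
Let $\chi(r)$ be a cut-off function equal to $1$ for $r\le\delta$ and supported in $r<2\delta$. On the trivial bundle over $X\setminus\{x_1,\ldots,x_k\}$, define a connection form by
\[
A=\chi f\sum_a\sigma_a\otimes u^j_a,\qquad f=\frac{s_j\lambda^2}{r^2+s_j\lambda^2},
\]
on the $j$-th ball, and by $A=0$ elsewhere. For $r\le\delta$, using \eqref{eq:triple} we compute
\begin{equation}\label{eq:F}
F_A=\frac{2s_j\lambda^2}{(r^2+s_j\lambda^2)^2}\sum_ae_a^-\otimes u^j_a,
\end{equation}
where $e_1^-=r^2\sigma_2\wedge\sigma_3-r\,dr\wedge\sigma_1$, and cyclically. For the flat metric, the forms $e_a^-$ are anti-self-dual, orthogonal and of constant length. So $A$ is the basic instanton of \cite{BPST} in singular gauge. It extends to a smooth connection on a $G$-bundle $P\to X$. This bundle has charge $k$, because the subgroup $\SU(2)$ of a long root generates $\pi_3(G)$, see \cite[\S 8]{AHS}.

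The metric differs from the flat one by $O(r^2)$. Hence $|A|\le Cf/r$ and
\begin{equation}\label{eq:bounds}
\|A\|_2\le C\lambda,\qquad |F_A|\le C\lambda^{-2},\qquad |F_A^+|\le\frac{C\lambda^2}{r^2+\lambda^2}.
\end{equation}
Let $\omega\in H$. Since $\omega$ is closed and $|A|\le C/r$, Stokes' theorem gives $\int dA\wedge\omega=0$. Moreover
\[
\tfrac12[A\wedge A]\wedge e_a=-2\chi^2f^2\,r\,dr\wedge\sigma_1\wedge\sigma_2\wedge\sigma_3\otimes u^j_a.
\]
We have $\int_0^\infty f^2r\,dr=s_j\lambda^2/2$ and $\int_0^\infty f^2r^2dr=O(\lambda^3)$, while $\omega=\omega(x_j)+O(r)$. Therefore
\begin{equation}\label{eq:leading}
\int_XF_A\wedge\omega=-2\pi^2\lambda^2\,\mu(M)(\omega)+O(\lambda^3).
\end{equation}

The formula for $A$ makes sense for any $M\in\cC^k$. Let $\dot A$ be its derivative along a tangent vector $v$ to $\cC^k$ at $M\in K$, with $|v|\le1$. Since $s_j\,\partial f/\partial s_j=f(1-f)$, the same computations give $|\dot A|\le Cf/r$ and
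\begin{equation}\label{eq:dot}
\begin{gathered}
\|\dot A\|_2\le C\lambda,\qquad |d_A^+\dot A|\le C\lambda^2/r^2,\\
\int_Xd_A\dot A\wedge\omega=-2\pi^2\lambda^2\,d\mu_M(v)(\omega)+O(\lambda^3).
\end{gathered}
\end{equation}
\end{step}

\begin{step}[Locate the small eigenvalues]\label{g2}
We use the trivialisation away from the $x_j$ to view forms with values in $\ad P$ as $\g$-valued forms. In this way $\cH=H\otimes\g$ becomes a space of bounded sections of $\Lambda^+\otimes\ad P$. If $\phi$ is of class $L^2_1$ on $P$, then $\phi\in L^4$, and $\nabla\phi=\nabla_A\phi-[A,\phi]$ lies in $L^{4/3}$. Cutting off near the $x_j$ shows that $\phi$ is a $\g$-valued form of class $L^{4/3}_1$ on the whole of $X$.

The Weitzenb\"ock formula for self-dual forms involves $F_A$ only through $F_A^+$, which is bounded by \eqref{eq:bounds}. With the inequalities of Kato and Sobolev, it gives
\begin{equation}\label{eq:weitz}
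\|\phi\|_4+\|\nabla_A\phi\|_2\le C(\|d_A^*\phi\|_2+\|\phi\|_2)
\end{equation}
for all self-dual $\phi$ of class $L^2_1$.

\begin{claim}
Consider a sequence of triples $(\lambda,M,\phi)$, with $\phi$ self-dual, such that $\lambda\to0$, $\|\phi\|_2=1$ and $\|d_A^*\phi\|_2\to0$. Then, along a subsequence, $\phi$ converges in $L^2$ to a non-zero element of $\cH$.
\end{claim}

Indeed, by \eqref{eq:bounds} and \eqref{eq:weitz} the sequence is bounded in $L^4$ and in $L^{4/3}_1$. By Rellich's theorem a subsequence converges in $L^1$, hence in $L^2$. Also
\[
\|d^*\phi\|_{4/3}\le C(\|d_A^*\phi\|_2+\|A\|_2\|\phi\|_4)\to0.
\]
So the limit is self-dual and coclosed, hence harmonic. This proves the Claim. Combining it with \eqref{eq:weitz}, we get for small $\lambda$:
\begin{equation}\label{eq:coercive}
\|\phi\|_4+\|\nabla_A\phi\|_2\le C\|d_A^*\phi\|_2\qquad\mbox{if $\phi$ is $L^2$-orthogonal to $\cH$}.
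\end{equation}
\end{step}

\begin{step}[Solve the linear equation modulo $\cH$]\label{g3}
For a self-dual $\psi\in L^2$, put
\[
\|\psi\|_{(\lambda)}=\|\psi\|_2+\lambda^{-1}\|\psi\|_{4/3}.
\]
By \eqref{eq:coercive}, the Lax--Milgram theorem and elliptic regularity, there are unique $\phi\in L^2_2$ and $\rho\in\cH$ such that
\[
d_A^+d_A^*\phi=\psi+\rho,\qquad\phi\perp\cH.
\]
Set $Q\psi=d_A^*\phi$. We show that $a=Q\psi$ satisfies
\begin{equation}\label{eq:Q}
\lambda^{-1}\|a\|_2+\|a\|_4+\|\nabla_Aa\|_2\le C\|\psi\|_{(\lambda)}.
\end{equation}

First, $\|a\|_2^2=\int\langle\psi,\phi\rangle\le C\|\psi\|_{4/3}\|a\|_2$ by \eqref{eq:coercive}. This bounds the first term. Next, since $a\in L^{4/3}_1(X)$, we have
\begin{equation}\label{eq:stokes}
\int_Xd_Aa\wedge\omega=\int_X[A\wedge a]\wedge\omega\qquad\mbox{for $\omega\in H$}.
\end{equation}
Pairing $\rho=d_A^+a-\psi$ with $\cH$, we deduce $\|\rho\|_2\le C(\|A\|_2\|a\|_2+\|\psi\|_2)$, and so $\|d_A^+a\|_2\le C\|\psi\|_2$. Further, $d_A^*a=d_A^*d_A^*\phi$ is a contraction of $F_A^+$ with $\phi$, whence $\|d_A^*a\|_2\le C\|a\|_2$. The Weitzenb\"ock formula for $1$-forms and \eqref{eq:bounds} now give
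\[
\|\nabla_Aa\|_2\le C(\|d_A^+a\|_2+\|d_A^*a\|_2+\lambda^{-1}\|a\|_2)\le C\|\psi\|_{(\lambda)}.
\]
The bound on $\|a\|_4$ follows from the inequalities of Kato and Sobolev.
\end{step}

\begin{step}[Solve the non-linear equation]\label{g4}
By \eqref{eq:bounds}, $|F_A^+|$ is at most $C\lambda/r$ and at most $C\lambda^2/r^2$. Hence $\|F_A^+\|_{(\lambda)}\le C\lambda$. By \eqref{eq:Q} and H\"older's inequality,
\[
\|[Q\psi\wedge Q\psi']^+\|_{(\lambda)}\le C\|\psi\|_{(\lambda)}\|\psi'\|_{(\lambda)}.
\]
For small $\lambda$, the contraction principle gives a unique solution of
\[
\psi=-F_A^+-\tfrac12[Q\psi\wedge Q\psi]^+
\]
in a ball of radius $C\lambda$. Put $a=Q\psi$ and $B=A+a$. Then $F_B^+=\rho\in\cH$, and
\begin{equation}\label{eq:a}
\|a\|_2\le C\lambda^2,\qquad\|F_B-F_A\|_2\le C(\|\nabla_Aa\|_2+\|a\|_4^2)\le C\lambda.
\end{equation}
From \eqref{eq:bounds}, \eqref{eq:leading}, \eqref{eq:stokes} and \eqref{eq:a} we obtain
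\begin{equation}\label{eq:obstruction}
\lambda^{-2}\int_XF_B^+\wedge\omega=-2\pi^2\mu(M)(\omega)+O(\lambda).
\end{equation}

For fixed $\lambda$, the left side depends continuously on $M\in K$. Indeed, as $K$ is small, $u^j$ is obtained from its value at the centre of $K$ by conjugation with $\exp\zeta_j(M)$, where $\zeta_j:K\to\g$ is smooth. A family of maps $X\to G$ equal to $\exp\zeta_j(M)$ near $x_j$ identifies all the bundles $P$. After this identification, $A$ is a smooth family of connections and $\cH$ is a continuous family of subspaces of $L^2$. So $Q$ and the fixed point $\psi$ vary continuously.

By \eqref{eq:obstruction}, the choice of $K$ and Brouwer's theorem, for each small $\lambda$ there is $M_\lambda\in K$ for which $F_B^+$ is orthogonal to $\cH$. Then $F_B^+=0$. From now on $M=M_\lambda$.

The connection $B$ is smooth, by the usual argument for critical exponents, cf.\ \cite[\S 4.4]{DK}. Namely, $\phi$ solves the elliptic equation
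$d_A^+d_A^*\phi+\frac12[a\wedge d_A^*\phi]^+=-F_A^+$.
On a small ball $a$ is small in $L^4$, so the Dirichlet problem for this linear operator is uniquely solvable both in $L^2_2$ and in $L^3_2$. Applying this to a cut-off of $\phi$ gives $\phi\in L^3_2$, and one concludes by bootstrapping.
\end{step}

\begin{step}[Check unobstructedness]\label{g5}
Suppose that $B$ is obstructed along a sequence $\lambda\to0$. Then there are self-dual forms $\phi$ with $d_B^*\phi=0$ and $\|\phi\|_2=1$. Since $F_B^+=0$, the Weitzenb\"ock formula gives $d^*d|\phi|^2\le C|\phi|^2$, hence $\|\phi\|_\infty\le C$. Thus $\|d_A^*\phi\|_2\le C\|a\|_2\to0$. By the Claim we may assume that $\phi$ converges in $L^2$, hence in $L^3$, to a non-zero $\xi\in\cH$. We may also assume that $M_\lambda$ converges to some $M_0\in K$.

Let $v$ be a vector field on $\cC^k$ with $|v|\le1$, and let $\dot A$ be the corresponding derivative at $M_\lambda$. As $|\dot A|\le C/r$ and $\phi$ is bounded, we can integrate by parts to get
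\[
0=\lambda^{-2}\int_X\langle d_B^+\dot A,\phi\rangle
=\lambda^{-2}\int_X\langle d_A^+\dot A,\phi\rangle+\lambda^{-2}\int_X\langle[a\wedge\dot A]^+,\phi\rangle.
\]
The last term is $O(\lambda)$, by \eqref{eq:dot} and \eqref{eq:a}. By \eqref{eq:dot}, $\lambda^{-2}d_A^+\dot A$ is bounded in $L^{3/2}$. So, in the limit, we may replace $\phi$ with $\xi$ in the other term, and \eqref{eq:dot} shows that $\xi$ annihilates $d\mu_{M_0}(v)$. This holds for all $v$, and contradicts the surjectivity of $d\mu_{M_0}$.
\end{step}

\begin{step}[Compute the holonomy]\label{g6}
The holonomy algebras of $B$ form a parallel subbundle of $\ad P$, in which $F_B$ takes its values. Let $\Pi$ be the orthogonal projection onto it. Suppose that $\Pi\neq1$ along a sequence $\lambda\to0$. In our trivialisation, $d\Pi=-[\ad(A+a),\Pi]$ tends to $0$ in $L^2$. By the Poincar\'e inequality, along a subsequence $\Pi$ converges in $L^2$ and almost everywhere to a constant $\Pi_0$. This is the orthogonal projection onto a proper subalgebra of $\g$.

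Fix $j$, and let $m(r)$ be the mean value of $|\Pi-\Pi_0|$ on the coordinate sphere of radius $r$ around $x_j$. Since $A$ has no radial component, $|\partial_r\Pi|\le C|a|$. For $\lambda\le r_1\le r_2\le\delta$ we get
\[
|m(r_1)-m(r_2)|\le C\int_{\lambda\le r\le\delta}\frac{|a|}{r^3}\le C\lambda^{-1}\|a\|_2\le C\lambda.
\]
The average of $m$ over $[\delta/2,\delta]$ tends to $0$, so $m\to0$ uniformly on $[\lambda,\delta]$. On the annulus $T=\{\lambda\le r\le2\lambda\}$, write
\[
(1-\Pi_0)F_A=(\Pi-\Pi_0)F_A+(1-\Pi)(F_A-F_B).
\]
Both terms tend to $0$ in $L^2(T)$, by \eqref{eq:bounds} and \eqref{eq:a}. In view of \eqref{eq:F}, this means that $(1-\Pi_0)u_a^j\to0$ for all $a$. So, if $M_0\in K$ is a limit point of $M_\lambda$, all the entries of $M_0$ lie in the image of $\Pi_0$. But they generate $\g$, a contradiction. Hence for small $\lambda$ the holonomy algebra of $B$ is $\g$, and its holonomy group is $G$.\qedhere
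\end{step}
\end{proof}

Main Theorem \ref{main:existence} is now proved. Together with the index formula of \cite{AHS}, it has the following consequence, where $h^\vee$ is the dual Coxeter number of $G$.

\begin{corollary}
For any metric on $X$ and all $k\ge t(G)(\lfloor b^+/2\rfloor+1)$, the moduli space of $G$-instantons of charge $k$ has a non-empty smooth open subset of dimension $4h^\vee k-(1-b_1+b^+)\dim G$.
\end{corollary}

\section{Sharpness of the bound}\label{sec:sharp}

The upper bounds in Main Theorem \ref{main:sharp} are given by Main Theorem \ref{main:existence}. For the lower bounds we use K\"ahler surfaces $S$, and we recall some facts from \cite[Chapter 6]{DK}.

An instanton of charge $k$ on $S$ and a representation of $G$ of dimension $r$ and Dynkin index $\iota$ define a holomorphic bundle $V$ of rank $r$, with $c_1(V)=0$ and $c_2(V)=\iota k$. Thus
\begin{equation}\label{eq:RR}
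\chi(V)=r\chi(\cO_S)-\iota k.
\end{equation}
The bundle $V$ is slope-semistable for the K\"ahler class, and its holomorphic sections are parallel. If the instanton is unobstructed, then $H^2(\ad P\otimes\C)=0$. By Serre duality this reads
\begin{equation}\label{eq:unob}
H^0(\ad P\otimes K_S)=0.
\end{equation}
We use the following representations, see \cite[\S 2]{LS} for their indices.
\[
\begin{array}{||c|c|c|c|c|c|c|c|c||}
\hline
G&\SU(n)&\Sp(n)&\Spin(n)&G_2&F_4&E_6&E_7&E_8\\
\hline\hline
r&n&2n&n&7&26&27&56&248\\
\hline
\iota&1&1&2&2&6&6&12&60\\
\hline
\end{array}
\]
In each case $t(G)=\lceil r/\iota\rceil$.

\subsection{The projective plane}

Take $S=\PP^2$ with the Fubini--Study metric, so that $b^+=1$. If the holonomy is $G$, then $V$ and $V^*$ have no non-zero parallel sections. Hence $H^0(V)=0$ and $H^2(V)=H^0(V^*(-3))^*=0$. So $\chi(V)\le0$, and \eqref{eq:RR} gives $k\ge t(G)$. This proves item \ref{sharp-i} of Main Theorem \ref{main:sharp}.

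\subsection{Elliptic surfaces}

For $m\ge1$, let $\pi:S\to\PP^1$ be a relatively minimal projective elliptic surface with a section and with $\chi(\cO_S)=m$. Writing $\mathsf f$ for the class of a fibre, we have
\[
K_S=(m-2)\mathsf f,\qquad K_{S/\PP^1}=m\mathsf f,\qquad b^+(S)=2m-1.
\]
Fix an ample divisor $L$ and put $L_s=L+s\mathsf f$. The following lemma is a standard property of polarisations close to the fibre, cf.\ \cite{Fr} and \cite[\S 5.3]{HL}. We include the proof in arbitrary rank.

\begin{lemma}\label{lem:fibre}
Let $V$ be an $L_N$-semistable bundle of rank $r$ with $c_1(V)=0$, where $N>0$. If $4N>r\,c_2(V)\,(L\cdot\mathsf f)$, then $V$ is semistable on the generic fibre of $\pi$.
\end{lemma}

\begin{proof}
Otherwise there are saturated subsheaves $V'\subset V$ whose first Chern class $D$ satisfies $D\cdot\mathsf f>0$. For all of them $-(D\cdot L)/(D\cdot\mathsf f)\ge N$, and the denominators are bounded. Choose $V'$ for which this ratio takes its least value $s$. Then $V$ is $L_s$-semistable and $D\cdot L_s=0$, so $V'$ and $V/V'$ are $L_s$-semistable.

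The class $D-\frac{D\cdot\mathsf f}{L\cdot\mathsf f}L_s$ is orthogonal to $\mathsf f$, so its square is non-positive by the Hodge index theorem. This gives $D^2\le-2s/(L\cdot\mathsf f)$. Let $r'$ be the rank of $V'$. Bogomolov's inequality for $V'$ and $V/V'$ yields
\[
-c_2(V)=\ch_2(V)\le\frac{D^2}{2r'}+\frac{D^2}{2(r-r')}\le\frac{2D^2}{r}\le-\frac{4N}{r\,(L\cdot\mathsf f)},
\]
against the assumption.
\end{proof}

Items \ref{sharp-ii} and \ref{sharp-iii} of Main Theorem \ref{main:sharp} follow from the next result, applied with $b=2m-1$.

\begin{proposition}
Let $G$ be $\SU(n)$, $\Sp(n)$ or $\Spin(2n)$, and give $S$ a K\"ahler metric of class $L_N$, with $N\gg0$. Then every unobstructed $G$-instanton on $S$ has charge $k\ge t(G)(m-1)$. If $G=\Sp(n)$ and $m$ is even, then $k\ge t(G)m$.
\end{proposition}

\begin{proof}
For these groups $t(G)=r/\iota$. We may assume $k<t(G)m$, and choose $N$ so that Lemma \ref{lem:fibre} applies to $V$ for all such $k$. By \eqref{eq:RR} we have to show that $\chi(V)\le r$, and that $\chi(V)\le0$ in the last case.

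On the generic fibre, $V$ is semistable of degree $0$. So its sections there span a trivial subbundle, whose rank $e\le r$ is their number. By Riemann--Roch and Serre duality on the fibre, $V^*$ also has $e$ sections there. Write
\[
\pi_*V=\bigoplus_{i=1}^e\cO(-a_i),\qquad\pi_*V^*=\bigoplus_{i=1}^e\cO(-a'_i).
\]
By relative duality, the quotient of $R^1\pi_*V$ by its torsion is $\bigoplus_i\cO(a_i'-m)$. The Leray spectral sequence then gives
\begin{equation}\label{eq:leray}
\chi(V)\le\sum_{i=1}^e(m-a_i-a_i').
\end{equation}
The summands provide sections $v_i$ of $V(a_i\mathsf f)$, which are generically independent, and non-zero sections $v_i'$ of $V^*(a_i'\mathsf f)$. By \eqref{eq:unob}, the bundle $\ad P\otimes\cO_S(c\,\mathsf f)$ can have a non-zero section only if $c\ge m-1$.

\begin{itemize}
\item Let $G=\SU(n)$. The twisted endomorphism $v_i\otimes v_i'$ has rank one, so its trace-free part is non-zero. Hence $a_i+a_i'\ge m-1$, and \eqref{eq:leray} gives $\chi(V)\le e\le r$.

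\item Let $G=\Sp(n)$. Then $V\simeq V^*$, so we can take $a_i'=a_i$, and $\ad P\otimes\C=S^2V$. The section $v_i^2$ shows that $2a_i\ge m-1$, so again $\chi(V)\le r$. If $m$ is even, then $2a_i\ge m$, and $\chi(V)\le0$.

\item Let $G=\Spin(2n)$. Again $a_i'=a_i$, and now $\ad P\otimes\C=\bigwedge^2V$. On a smooth fibre $P$ is topologically trivial, so $V$ deforms to the trivial bundle of rank $2n$ through orthogonal bundles. On an elliptic curve, the parity of $h^0$ is constant in such a deformation \cite{At,Mu}. Hence $e$ is even. The sections $v_{2i-1}\wedge v_{2i}$ are non-zero, so $a_{2i-1}+a_{2i}\ge m-1$. Once more \eqref{eq:leray} gives $\chi(V)\le e\le r$.\qedhere
\end{itemize}
\end{proof}

\end{document}
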